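# Entropy Production under Detailed Balance for an Open Set of Stochastic Ising Models

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a spin-flip dynamics in detailed balance with a potential, every Gibbs measure is stationary and reversible. Holley and Stroock proved that in dimensions one and two there are no other stationary measures, and Liggett asked whether this remains true in higher dimensions. We show that it does not, and that the failure requires no fine tuning. For every large $d$ we construct an open set of bounded finite-range potentials on $\mathbb Z^d$ with the following property. Every uniformly positive finite-range dynamics in detailed balance with one of them has a continuum of mutually singular stationary measures whose entropy production is positive and finite. None of these measures is Gibbs. The set is open under perturbations of all local terms, with no symmetry imposed. The construction uses $\mathbb Z_2$ lattice gauge theory to protect an almost conserved charge, which carries free energy in from infinity. The potentials are not translation invariant.

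## Introduction

Spin-flip dynamics such as the heat-bath and Metropolis algorithms serve both to sample lattice models and to describe their relaxation. Their rates are chosen to satisfy detailed balance, which makes the Gibbs measures reversible. In a finite system with positive rates there is only one stationary measure, so the steady state carries no current and produces no entropy. In an infinite system detailed balance is only a local condition, and one has to ask whether it still excludes irreversible steady states.

Holley [7] showed with a free energy argument that, for a translation invariant model, all translation invariant stationary measures are Gibbs. Holley and Stroock [8] removed translation invariance, of both the measure and the finite-range potential, in dimensions one and two. Jahnel and Köppl [9] extended their method to exclude periodic orbits in the same dimensions. The case $d\ge3$ is Problem IV.7.1 in Liggett's book [12]. Lammers and Toninelli [10] found a non-reversible stationary measure on a regular tree, with couplings that grow without bound. They note that on $\mathbb Z^d$ the answer is expected to be the same as in low dimensions.

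A second question is whether such a steady state could be *stable*. Bennett and Grinstein [2] argued that non-ergodic behavior that survives generic changes of the parameters is a feature of irreversible rules, whereas under detailed balance it needs tuning. The mechanism behind this is familiar: a small field tilts two competing phases by an amount proportional to the volume, and this overcomes any surface barrier. One might therefore hope that the Holley–Stroock theorem holds in all dimensions at least for generic potentials.

In this paper we disprove both the general statement and its generic version. For every sufficiently large $d$ we construct a bounded finite-range potential $\Phi^0$ on $\mathbb Z^d$. We then prove (Theorem 3.7) that for *every* finite-range potential uniformly close to $\Phi^0$, and *every* choice of bounded, uniformly positive, finite-range rates in detailed balance with it, there are uncountably many stationary measures that are singular to all Gibbs measures. Each has positive and finite entropy production. We do not treat translation invariant potentials, and in particular we do not settle the case of the nearest-neighbor ferromagnet.

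The steady states are fed from infinity, a possibility that also arises for deterministic gradient flows in dimension three and higher [5]. We build a network on which particles hop and are only rarely created or destroyed, and we impose a chemical potential far away. Each bit of the network is stored as a flux line in Wegner's gauge theory [18]. Changing the bit moves a membrane of area $L^2$, but gauge fluctuations hide the membrane, so a perturbation sees only a line of length of order $L$.

The use of gauge invariance to obtain a perturbatively stable memory is due to Poulin, Melko and Hastings [13]. It was made rigorous for a uniform field by Stahl, Placke, Khemani and Li [16] and for general perturbations by Thorngren [17]; see also [1]. These works concern metastable states of finite systems. We need a version of their gauge averaging along paths of single flips, and we prove it here. Our other tools are the entropy method of [6], path estimates as in [3], a bond representation as in [4], and a way of moving particles through a disordered medium in the spirit of [14].

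The paper has four sections. Section 1 fixes the setting and defines the entropy production. Section 2 constructs the potential and describes its perturbations. Section 3 bounds the entropy production of a driven finite system, shows that the drive is felt at finite distance, and passes to the limit. Section 4 summarizes the result and lists open questions. Two geometric lemmas are proved in Appendix A.

## 1. Detailed Balance, Gibbs Measures, and Entropy Production

Let $\Omega=\{-1,1\}^{\mathbb Z^d}$. We write $\sigma^p$ for $\sigma$ with the spin at $p$ reversed, and $\nabla_p\psi(\sigma)=\psi(\sigma^p)-\psi(\sigma)$.

A potential of range $r$ is a family $\Phi=(\Phi_Y)$, indexed by the nonempty sets $Y\subset\mathbb Z^d$ of $\ell^\infty$-diameter at most $r$, where $\Phi_Y$ is a function of the spins in $Y$. The potentials with $\|\Phi\|=\sup_Y\|\Phi_Y\|_\infty<\infty$ form a Banach space $\mathcal B_r$. A probability measure is Gibbs if, for each finite $\Lambda$, its conditional law given the configuration $\xi$ outside $\Lambda$ is
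$$\mu_\Lambda^\xi\propto\exp\Big(-\sum_{Y\cap\Lambda\ne\emptyset}\Phi_Y\Big).$$
We consider the Markov process with generator $\mathcal L\psi=\sum_pc_p\nabla_p\psi$.

**Assumption 1.1.**

- The rate $c_p$ depends only on the spins within a fixed distance of $p$.
- The rates are bounded above and bounded away from zero, uniformly in $p$ and $\sigma$.
- The function $c_p\exp(-\sum_{Y\ni p}\Phi_Y)$ does not depend on the spin at $p$.

The heat-bath and Metropolis rates of any $\Phi\in\mathcal B_r$ satisfy this assumption. We use two standard facts from [12, Chapters I and IV]. First, $\nu$ is stationary if and only if $\nu(\mathcal L\psi)=0$ for all local $\psi$. Second, $\nu$ is reversible if and only if it is Gibbs, and this holds if and only if each measure $c_p\nu$ is invariant under $\sigma\mapsto\sigma^p$.

The entropy production of $\nu$ is
$$EP(\nu)=\sum_pR\big(c_p\nu\,\big|\,(c_p\nu)^p\big),\tag{1.1}$$
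where $R$ is the relative entropy and $(c_p\nu)^p$ is the image of $c_p\nu$ under the flip at $p$. For a finite stationary system, (1.1) is the relative entropy per unit time between the law of the path and that of its time reversal [11, 15]. Each term is nonnegative and weakly lower semicontinuous in $\nu$. The sum vanishes exactly when $\nu$ is Gibbs.

**Constants.** The symbol $C_0$ denotes universal numbers. We fix $\eta>0$ so small that every quantity $C_0\eta$ occurring below is at most $1/100$, and we set $\zeta=\eta^2/240$. The symbol $C$ denotes numbers that depend only on $\eta$. The remaining parameters are chosen in this order:

1. even integers $k_0$ and $k_1=4k_0$, and a number $C_1\ge1$, all given by Lemma 3.2 and depending only on $\eta$;
2. $\theta=1/C_1$, and an integer $D\ge 60(\log4+3\theta/2)/(\zeta\theta)$;
3. a large $\beta\ge1/\eta$, and then a large integer $n_0$.

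For $n\ge n_0$ put
$$L_n=\lceil\theta n/\beta\rceil,\qquad R_n=\big\lceil(4^ne^{3\theta n/2})^{1/D}\big\rceil,\qquad M_n=R_n^D.$$
Then $L_{n+1}-L_n\in\{0,1\}$, and $n_0$ is chosen so that $L_{n_0}$ is large.

We write $F\lesssim G$ if $F\le C'n^{C'}G$. Here $C'$ may depend on the potential and the rates, but not on $n$ or on the parameters $N,\xi,\alpha$ of Section 3. Up to constant factors, $e^{\beta L_n}$ equals $e^{\theta n}$ and $M_n$ equals $4^ne^{3\theta n/2}$. By the choice of $D$,
$$R_n^{60}\lesssim e^{\zeta\theta n}.\tag{1.2}$$

## 2. A Gauge Theory with an Almost Conserved Charge

### 2.1. The Network

Place the cubes $V_n=\{1,\dots,R_n\}^D$, $n\ge n_0$, one after another along the first axis of $\mathbb Z^D$, and take the nearest-neighbor graph on their union. Replace each vertex $v$ by a path with $2D$ vertices, and attach each edge at $v$ to a different vertex of that path. Then subdivide every edge, old or new, into $k_1$ edges.

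We call the vertices of the resulting graph *nodes*. The graph has degree at most three, and its nodes of degree three are at distance at least $k_1$ from each other.

Each node has a *home* in $\mathbb Z^D$. The nodes on the path replacing $v$ have home $v$. The nodes subdividing an old edge $vv'$ have home $v$ or $v'$, according to the half in which they lie. A node with home in $V_n$ has *level* $n$. A node is either empty or occupied, and a particle at a node $x$ of level $n$ has charge $\lambda_x=2^{-n}$.

There are two kinds of *moves*, each with two patterns.

- An edge between nodes of the same level carries a *hop*, with patterns $(1,0)$ and $(0,1)$ on its ends.
- An edge $x_*y_*$ from level $n$ to level $n+1$ carries a *gear*. If $z_*$ is the node following $y_*$, the patterns on $(x_*,y_*,z_*)$ are $(1,0,0)$ and $(0,1,1)$.

The two patterns of a move $m$ have the same total charge $\lambda_m$. Each node belongs to at most three moves.

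We give each node two *data bits* and each move two *clock bits*. Clock bits take their home and level from the first node of the move. A move is *active* if its clock is not $(0,0)$. We impose the following *rules*.

- **(R1)** Two distinct moves with a common node are not both active.
- **(R2)** If the clock of a move is $(1,0)$, then both data bits at each of its nodes agree with the first pattern. If the clock is $(0,1)$, they agree with the second.
- **(R3)** The data bits of a node are equal, unless a move containing it has clock $(1,1)$.

There is one rule for each pair of overlapping moves, one for each move, and one for each node. A rule involves at most eight bits, and a bit enters at most $C_0$ rules.

A move can be executed one bit at a time without breaking a rule. Its clock runs through $(0,0),(1,0),(1,1),(0,1),(0,0)$, or through the reverse sequence, and the data bits are changed while the clock is $(1,1)$.

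For a configuration $s$ of bits, let $s_x$ be the first data bit of $x$. The total charge is the formal sum
$$Q(s)=\sum_{m\text{ active}}\lambda_m+\sum_{x\text{ in no active move}}\lambda_xs_x .$$
Let $B(x,k)$ consist of the data bits of the nodes within distance $k$ of $x$, together with the clock bits of the moves all of whose nodes are within that distance.

**Lemma 2.1.** *Let $s,s'$ differ in a single bit, which belongs to $x$ or to a move containing $x$. If both satisfy all rules involving only bits of $B(x,10)$, then $Q(s)-Q(s')=0$.*

*Proof.* A data bit of $x$ affects $Q$ only when no move containing $x$ is active. In that case (R3) fails for $s$ or for $s'$. A change between two nonzero values of a clock does not affect $Q$.

Finally, suppose that the clock of $m$ changes between $(0,0)$ and one of $(1,0),(0,1)$. By (R1), no overlapping move is active. By (R2), the nodes of $m$ carry total charge $\lambda_m$. Hence $Q$ is unchanged. ∎

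### 2.2. The Potential

To each bit $i$ of level $n$ we attach a box
$$X_i=[-(A+1)L,L]\times[-L,L]\times[0,30L],\qquad L=L_i:=L_n,$$
where $A$ is a universal integer chosen in Lemma 3.2. A vertex, edge or face of the unit grid in $X_i$ is *inner* if it is not contained in $\partial X_i$.

Each inner face carries a spin. We identify a configuration with its set of faces of spin $-1$, and we add sets modulo two. For a set $S$ of inner faces, $\partial S$ is the set of inner edges lying on an odd number of faces of $S$. A *cycle* is a set of inner edges with even degree at every inner vertex. Every $\partial S$ is a cycle, and cycles may end on $\partial X_i$.

The *flux* in $X_i$ is $F_i=\partial\sigma$. The *column* consists of the edges $\{(0,0)\}\times[u-1,u]$ for $1\le u\le30L$. We set $s_i(u)=1$ if the $u$-th column edge belongs to $F_i$, and $s_i(u)=0$ otherwise. Thus each height $u$ carries a configuration $s(u)$ of bits. Define the formal energy
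$$E=\sum_i|F_i\setminus\text{column}|+\sum_{\text{rules}}\sum_u\mathbf 1\{\text{the rule fails for }s(u)\}+\frac{\eta}{30}\sum_{i\text{ clock}}\sum_us_i(u).\tag{2.1}$$
A rule is imposed at the heights common to the boxes of its bits.

Label the boundedly many bits with a given home by $1,2,\dots$. Put the spin of a face of $X_i$ at the point
$$(\text{home of }i,\ \text{label of }i,\ \text{twice the center of the face})\in\mathbb Z^{D+4}.$$
Then $\beta E$ is the Hamiltonian of a potential $\Phi^0\in\mathcal B_{r_0}$ for some finite $r_0$. For $d\ge d_0:=D+4$ we regard $\mathbb Z^{D+4}$ as a subset of $\mathbb Z^d$. Unused sites carry no interaction in $\Phi^0$.

The *decoded* bit $\hat s_i$ is $1$ if $s_i(u)=1$ at more than half of the heights, and is $0$ otherwise. We put $h=Q(\hat s)$. Flipping a spin in a box of level $n$ changes $h$ by at most $C_02^{-n}$.

Let $\gamma_i$ be a smallest subset of $F_i\setminus\text{column}$ such that $\gamma_i\cup(F_i\cap\text{column})$ is a cycle, with ties broken by a fixed rule. Put $\ell_i=|\gamma_i|$.

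**Lemma 2.2.** *The set $\gamma_i$ is an edge-disjoint union of paths that start on the column and end on the column or on $\partial X_i$. If $\ell_i<L_i$, then $s_i(u)=\hat s_i$ at all but $\ell_i$ heights.*

*Proof.* Identify all boundary vertices. By minimality $\gamma_i$ becomes a forest, and its inner vertices of odd degree lie on the column. Decompose the forest into paths between vertices of odd degree, and cut these paths at the boundary vertex. This proves the first claim.

If $\ell_i<L_i$, no path reaches a vertical side of the box. Summing degrees over the inner vertices at a given height shows that the number of vertical edges of $\gamma_i\cup(F_i\cap\text{column})$ has the same parity in every layer. The set $\gamma_i$ has vertical edges in at most $\ell_i$ layers. At the other heights $s_i$ is therefore constant, and these heights are a majority. ∎

For a node $x$, let $e_x$ be the sum of $\ell_i$ over $i\in B(x,10)$, plus all rule and clock terms of (2.1) that involve only bits of $B(x,10)$.

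A bit $i$ is *clean* if $s_i(u)=\hat s_i$ at all but $\eta L_i$ heights and, in the case of a clock bit, $\hat s_i=0$. A node is *clean* if its data bits and the clock bits of the moves containing it are clean, and its two decoded data bits agree.

**Lemma 2.3.** *Let $x$ have level $n$, and put $L=L_n$.*

*(a) Suppose that $p$ lies in the box of a bit belonging to $x$ or to a move containing $x$. If $\nabla_ph(\sigma)\ne0$, then $e_x(\sigma)\ge2L-2$.*

*(b) If $x$ is not clean, then $e_x\ge4\zeta L$.*

*Proof.* (a) Let $i$ be the bit. The flip changes $s_i$ at only one height, and it changes $\hat s_i$. Hence $s_i$ takes each value at least $15L_i-1$ times, and Lemma 2.2 gives $\ell_i\ge L_i$.

By Lemma 2.1, some rule within $B(x,10)$ fails for $\hat s(\sigma)$ or for $\hat s(\sigma^p)$. If another bit $j$ of that rule has $\ell_j\ge L_j$, we are done. Otherwise each such bit equals its decoded value at all but $L+1$ heights. The rule then fails in $\sigma$ at no fewer than
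$$(15L-16)-30-8(L+1)\ge2L$$
heights. The term $30$ allows for boxes of different heights.

(b) Suppose that $e_x<4\zeta L$. Then $e_x<\eta^2L_i/30$ for each $i\in B(x,10)$. All these bits are clean, by Lemma 2.2 for data bits and by the last sum in (2.1) for clock bits. If the decoded data bits of $x$ differed, (R3) would fail at more than $L$ heights, contradicting the bound on $e_x$. ∎

### 2.3. Perturbations

Fix $r\ge r_0$, and let $\Phi=\Phi^0+\Psi$ with $\Psi\in\mathcal B_r$ and $\|\Psi\|\le\delta\le1/10$. Write
$$e^{2\delta-\Psi_Y}=1+U_Y,\qquad e^\delta-1\le U_Y\le e^{3\delta}-1 .$$
The ratio of any two values of $U_Y$ is at most $4$.

Given $\sigma$, declare the sets $Y$ *open* independently, with probabilities $U_Y/(1+U_Y)\le3\delta$. Let $\omega$ be the family of open sets. We extend every measure on $\Omega$ to pairs $(\sigma,\omega)$ by this kernel. For a finite-volume Gibbs measure $\mu$, keeping only the terms that meet the volume, we obtain
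$$\mu(\sigma,\omega)\propto e^{-\beta E(\sigma)}\prod_{Y\in\omega}U_Y(\sigma).\tag{2.2}$$

Let $\mathcal G_i$ be the family of cycles contained in some connected set of edges that contains the column, has at most $(A+32)L_i$ edges, and avoids the side $\{x_1=-(A+1)L_i\}$. Counting connected sets gives $|\mathcal G_i|\le e^{CL_i}$.

By Lemma A.1, each $\Gamma\in\mathcal G_i$ has a *sweep*. This is a sequence $\emptyset=S^0,\dots,S^k$ of sets of inner faces, each obtained from the previous one by adding a face, such that
$$\partial S^k=\Gamma,\qquad k\le CL_i^2,\qquad|\partial S^l|\le CL_i .$$
When $\Gamma$ is the column, each $\partial S^l$ consists of an initial segment of the column and at most $L_i+1$ other edges.

**Lemma 2.4 (Gauge averaging).** *Let $\delta$ be small enough, depending on $d$ and $r$. For each bit $i$ there is an event "$X_i$ is good", determined by the open sets that meet its spins, whose conditional probability given $\sigma$ is at least $1-e^{-2\beta L_i}$.*

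*On this event, each $\Gamma\in\mathcal G_i$ has a sequence of at most $CL_i^3$ flips in $X_i$, determined by $\Gamma$ and those open sets, with the following properties. Its total effect is to add a set $S_\omega(\Gamma)$ with $\partial S_\omega(\Gamma)=\Gamma$. For the set $S'$ added after any number of steps, and for every $\sigma$,*
$$E(\sigma+S')\le\max_lE(\sigma+S^l)+\eta L_i,\qquad e^{-L_i}\le\prod_{Y\in\omega}\frac{U_Y(\sigma+S')}{U_Y(\sigma)}\le e^{L_i}.\tag{2.3}$$

The proof is in Appendix A. We fix such a $\delta$ from now on.

**Remark 2.5.** The set $S_\omega(\Gamma)$ may have of order $L^2$ faces, yet the perturbation changes the weight by at most $e^L$. This is the only place where gauge invariance is needed. If the bits were blocks of an Ising ferromagnet, a field $\delta$ would change the weight by a factor of order $e^{\delta L^2}$, which overwhelms a barrier of order $\beta L$.

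**Remark 2.6.** Executing a move requires one horizontal flux line at a time, at a cost of about $\beta L_n\approx\theta n$. Changing the charge requires two, by Lemma 2.3(a). The exponent $3/2$ in $M_n$ lies between these two costs. Level $n$ then has enough nodes to conduct the charge, and too few to leak it.

## 3. Entropy Production for the Driven Process

Fix rates satisfying Assumption 1.1, a number $\alpha\in[-1,1]$, and a level $N>n_0$. Let $\Lambda=\Lambda_N$ be a cube containing all boxes of level at most $N+1$, with $\Lambda_N\uparrow\mathbb Z^d$. Fix a boundary condition $\xi$, and put
$$\mu=\mu_\Lambda^\xi,\qquad\mu_\alpha\propto e^{\alpha h}\mu,$$
where $h$ is restricted to its finitely many terms that depend on spins in $\Lambda$.

The *reservoir* consists of the spins in $\Lambda$ that belong to boxes of level at least $N$. The other spins in $\Lambda$ form the *bulk*. Consider the irreducible chain on bulk configurations with rates $\mu_\alpha(c_p\mid\text{bulk})$. Let $\nu$ be the measure under which the bulk has the stationary law of this chain, and the reservoir has its conditional law under $\mu_\alpha$.

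Write $\nu=g^2\mu_\alpha$ with $g>0$. The function $g$ depends only on the bulk, and
$$\sum_{p\in\text{bulk}}\nu(c_p\nabla_p\psi)=0\quad\text{for every function }\psi\text{ of the bulk}.\tag{3.1}$$
The relation $\nu=g^2\mu_\alpha$ also holds for the extensions to $(\sigma,\omega)$. When $\alpha=0$, detailed balance gives $\nu=\mu$. For $W\subset\Lambda$ define
$$\mathcal E(W)=\sum_{p\in W}\mu_\alpha\big(|\nabla_pg|^2\big),\qquad\mathcal E=\mathcal E(\Lambda).$$
The reservoir contributes nothing to these sums.

### 3.1. Entropy Production in Finite Volume

Let $EP_N$ be the sum (1.1) for $\nu$, restricted to the bulk.

**Lemma 3.1.** *There is a constant $C'$, depending only on the bounds for the rates, such that*
$$EP_N+\mathcal E\le C'\alpha^2\sum_{p\in\text{bulk}}\nu\big(|\nabla_ph|^2\big).$$

*Proof.* Put $f=\nu/\mu$ and $k_p=\mu c_p$. By detailed balance, $k_p$ is invariant under the flip at $p$. Apply (3.1) to $\psi=\log g^2=\log f-\alpha h+\text{const}$ and symmetrize. With sums over $\sigma$ and bulk sites $p$, this gives
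$$2EP_N=\sum k_p\,\nabla_pf\,\nabla_p\log f=\alpha\sum k_p\,\nabla_pf\,\nabla_ph .$$
Set
$$\mathcal D=\sum k_p|\nabla_p\sqrt f|^2,\qquad\mathcal V=\alpha^2\sum k_pf|\nabla_ph|^2 .$$
Since $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$, the left side is at least $4\mathcal D$. By Cauchy–Schwarz, the right side is at most $2\sqrt{\mathcal D\mathcal V}$. Hence $\mathcal D\le\mathcal V/4$ and $EP_N\le\mathcal V/2$.

Finally,
$$\sqrt{\mu_\alpha(\sigma)}\,\nabla_pg(\sigma)=\sqrt{\mu(\sigma)}\Big(\sqrt{f(\sigma^p)}\,e^{-\alpha\nabla_ph(\sigma)/2}-\sqrt{f(\sigma)}\Big).$$
The increments of $h$ are bounded and the rates are bounded below, so $\mathcal E\le C'(\mathcal D+\mathcal V)$. ∎

To close this estimate, we show that a local defect is either rare or costs Dirichlet energy. Let $W_x$ be the set of spins in the boxes of $B(x,k_0)$.

**Lemma 3.2.** *With suitable choices of $A,k_0,C_1$ and $\beta$, every node $x$ of level $n\le N$ satisfies*
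$$\nu(e_x\ge tL_n)\lesssim e^{-(t-2\zeta)\theta n}+e^{C_1\theta n}\,\mathcal E(W_x),\qquad0\le t\le2 .$$

*Proof.* Put $L=L_n$, and suppose that $e_x\ge tL$. We first find cycles $\Gamma_i\in\mathcal G_i$ for $i\in B(x,k_0)$, some possibly empty, whose addition to the flux lowers $E$ by at least $(t-\zeta)L$.

*Case 1: some $i\in B(x,k_0)$ has $\ell_i>AL_i$.* Follow the paths of Lemma 2.2, each from the column, until $AL_i$ edges have been traversed. If the last vertex is inner and off the column, join it to $\partial X_i$ by a straight segment in the second coordinate direction. Add column edges to obtain a cycle in $\mathcal G_i$.

Adding this cycle lowers the first sum in (2.1) by at least $(A-2)L_i$. It changes the other two sums by at most $C_0L_i$. For $A$ large, $E$ decreases by at least $2L$.

*Case 2: $\ell_i\le AL_i$ for all $i\in B(x,k_0)$.* To *reset radius $k$* means to add the cycle $\gamma_i\cup(F_i\cap\text{column})$ for each $i\in B(x,k)$. This removes each $\gamma_i$ and sets these bits to zero at all heights. All rule and clock terms involving only $B(x,k)$ then vanish.

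Say that a move *straddles* $k$ if it has a node within distance $k$ of $x$ and a node beyond that distance. A reset creates no new failure of (R1) or (R3). It can create a failure of (R2) only for a straddling move, and only at a height where that move is active.

Let $q_k$ count the pairs $(i,u)$ with $s_i(u)=1$, where $i$ is a clock bit of a move straddling $k$. If $q_k\le\zeta L$ for some $k\in\{10,12,\dots,k_0-2\}$, then resetting radius $k$ lowers $E$ by at least $e_x-\zeta L$.

Otherwise we reset radius $k_0$. A move has diameter at most two, so the moves straddling different even radii are distinct. The reset therefore removes clock energy at least $(\eta/30)\zeta L(k_0-10)/2$. Since $k_1=4k_0$, the ball contains at most one node of degree three, and at most six moves straddle $k_0$. They create at most $180(L+1)$ failures. For $k_0$ large, $E$ again decreases by at least $2L$.

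*The probability estimate.* There are at most $C$ boxes in $B(x,k_0)$, and hence at most $e^{CL}$ possible families of cycles. Fix one family. Let $\mathcal A$ be the event that it is the chosen family and that all these boxes are good.

Let $T$ add the sets $S_\omega(\Gamma_i)$. For each $\omega$, this is a bijection of the spin configurations. By (2.2) and (2.3), on $\mathcal A$,
$$\mu_\alpha(\sigma,\omega)\lesssim e^{-(t-\zeta)\beta L+CL}\mu_\alpha(T\sigma,\omega).$$
The tilt contributes only a bounded factor, because at most $C$ decoded bits change. Since $\mu_\alpha(g^2)=1$, it follows that
$$\nu(\mathcal A)\le2\mu_\alpha\big(\mathbf 1_{\mathcal A}(g\circ T)^2\big)+2\mu_\alpha\big(\mathbf 1_{\mathcal A}(g\circ T-g)^2\big)\lesssim e^{-(t-\zeta)\beta L+CL}+\mu_\alpha\big(\mathbf 1_{\mathcal A}(g\circ T-g)^2\big).$$

For the last term, perform the flips of Lemma 2.4 one box after another. There are at most $CL^3$ flips. Along the sweeps the flux differs from that of $\sigma$ on at most $CL$ edges. By (2.3), every configuration $\sigma'$ that is visited satisfies
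$$\mu_\alpha(\sigma,\omega)\lesssim e^{C\beta L}\mu_\alpha(\sigma',\omega).$$
For fixed $\omega$ and a fixed step, the map $\sigma\mapsto\sigma'$ is a translation. Cauchy–Schwarz and a change of variables at each step therefore give
$$\mu_\alpha\big(\mathbf 1_{\mathcal A}(g\circ T-g)^2\big)\lesssim e^{C\beta L}\mathcal E(W_x).$$

Sum over the families, and take $\beta$ so large that the factors $e^{CL}$ together are at most $e^{\zeta\beta L}$. The probability that some box is not good is $\lesssim e^{-2\beta L}$. This proves the estimate, with $C_1$ depending only on $\eta$. ∎

**Proposition 3.3.** *There is $\alpha_0\in(0,1]$ such that $EP_N+\mathcal E\le1$ whenever $|\alpha|\le\alpha_0$, for all $N$ and $\xi$.*

*Proof.* Only spins adjacent to a column can change $h$. Level $n$ has at most $C'M_n$ nodes, and each spin belongs to at most $C$ of the sets $W_x$. Lemmas 2.3(a) and 3.2, with $C_1\theta=1$, give
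$$\sum_{p\in\text{bulk}}\nu\big(|\nabla_ph|^2\big)\le C'\sum_nn^{C'}4^{-n}\Big(M_ne^{-(2-2\zeta)\theta n}+e^n\,\mathcal E\Big)\le C''(1+\mathcal E).$$
The series converges because $4^{-n}M_n\lesssim e^{3\theta n/2}$ and $e<4$. By Lemma 3.1, $EP_N+\mathcal E$ is at most a constant times $\alpha^2(1+\mathcal E)$. Since $\mathcal E$ is finite, the claim follows for small $\alpha$. ∎

### 3.2. Transport of the Chemical Potential

From now on $|\alpha|\le\alpha_0$ and $n$ is large. We construct an observable that measures the chemical potential at level $n$.

Represent each $v\in V_n$ by the first node of the path replacing it. Let $I_n$ be the set of representatives of $V_n\cap((r+1)\mathbb Z)^D$. Then $|I_n|\ge M_n/C'$. No set of diameter at most $r$ meets the data boxes of two different nodes of $\bigcup_nI_n$.

Independently of everything else, choose for each $n$ a uniform vertex $o_n\in V_n$ and a uniform gear $(x_*,y_*,z_*)$ between levels $n$ and $n+1$. We include these variables in all our probability spaces. We write $\mathbb P$ and $\mathbb E$ for probability and expectation under the extended measure $\nu$.

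Join two vertices of a cube by changing their coordinates one at a time, in a fixed order, and lift this route to the network. For $x\in I_n$, let $P_x$ be the path from $x$ to $o_n$. Let $P_n^*$ be the union of the paths from $o_n$ to $x_*$ and from $o_{n+1}$ to $y_*$ and $z_*$. These paths have $\lesssim R_n$ nodes.

A route between two independent uniform vertices of $V_n$ visits a given vertex with probability at most $DR_n^{1-D}$. Restricting one endpoint to a face of the cube increases this bound by a factor $\lesssim R_n$. Consequently, if $x$ is uniform in $I_n$,
$$\text{a given node is within distance }10\text{ of }P_x\text{ or }P_n^*\text{ with probability}\lesssim R_n^2/M_n.\tag{3.2}$$

Call a node *regular* if it is clean, and if its data boxes and the clock boxes of its moves are good. Let $\chi_x$ be the indicator that all nodes within distance $10$ of $P_x$ are regular. Define $\chi_n^*$ in the same way from $P_n^*$.

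For $x\in I_n$, let $T_x$ add $S_\omega(\text{column})$ in both data boxes of $x$ if they are good, and let it be the identity otherwise. The maps $T_x$ are commuting involutions, and they preserve the regularity of every node. Put
$$w_x=\frac{\mu(T_x\sigma,\omega)}{\mu(\sigma,\omega)},\qquad a_x=\chi_x\,\hat s_x\min(1,w_x),\qquad b_x=\chi_x(1-\hat s_x)\min(1,w_x).$$
These are local functions that do not depend on $N,\xi$ or $\alpha$, for $n\le N$. They are invariant under $T_y$ for $y\ne x$.

Let $\bar a_n$ and $\bar b_n$ be the averages of $a_x$ and $b_x$ over $I_n$, and define
$$\rho_n=\frac{\bar a_n}{\bar a_n+\bar b_n},$$
with $\rho_n=1/2$ if the denominator vanishes.

The weight $\mu\min(1,w_x)$ is invariant under $T_x$. On $\{a_x>0\}$, the map $T_x$ lowers $h$ by $2^{-n}$. Hence, for every bounded $\psi$,
$$\mu_\alpha(a_x\psi)=e^{\alpha2^{-n}}\mu_\alpha(b_x\,\psi\circ T_x).\tag{3.3}$$

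**Lemma 3.4.** *There is $c'>0$ such that*
$$\mathbb P\big(\bar a_n+\bar b_n<c'e^{-\theta n/100}\big)\lesssim e^{-\zeta\theta n}\quad(n\le N),\qquad\mathbb P(\chi_n^*=0)\lesssim e^{-\zeta\theta n}\quad(n<N).$$

*Proof.* By Lemmas 2.3(b), 2.4 and 3.2, a node $y$ near one of the paths fails to be regular with probability $\lesssim e^{-2\zeta\theta n}+e^n\mathcal E(W_y)$. Sum over these nodes, using (3.2), (1.2) and $\mathcal E\le1$. Both $\mathbb P(\chi_n^*=0)$ and the average of $\mathbb P(\chi_x=0)$ over $I_n$ are then
$$\lesssim R_ne^{-2\zeta\theta n}+R_n^2e^n/M_n\lesssim e^{-\zeta\theta n}.$$

Suppose that $\chi_x=1$. The rules involving the data bits of $x$ hold both before and after $T_x$, except at heights where a nearby bit differs from its decoded value. Thus $E$ changes by at most $C_0\eta L_n$. By (2.3) and $\beta\ge1/\eta$, we get $\min(1,w_x)\ge2c'e^{-\theta n/100}$ for some $c'>0$.

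By Markov's inequality, $\chi_x=1$ for at least half of the nodes $x\in I_n$, except with probability $\lesssim e^{-\zeta\theta n}$. This gives the first bound. ∎

For $x\in I_n$ and distinct $y,z\in I_{n+1}$, put
$$T=T_xT_yT_z,\qquad G=\chi_n^*a_xb_yb_z .$$
On $\{G>0\}$, the map $T$ replaces one particle of level $n$ by two particles of level $n+1$. Applying (3.3) three times, the exponential factors cancel, and
$$\mu_\alpha(G\,\psi\circ T)=\mu_\alpha(\chi_n^*b_xa_ya_z\,\psi).\tag{3.4}$$

**Lemma 3.5.** *For $n<N$, the average $\Delta_n$ of $\mu_\alpha\big(G(g\circ T-g)^2\big)$ over $x,y,z$ satisfies $\Delta_n\lesssim4^{-n}e^{-2\theta n/5}$.*

*Proof.* Fix the paths and suppose that $G>0$. We first realize $T$ by moves on the decoded configuration.

The contents of the two ends of a simple path within one level can be exchanged by hops. We may assume that the first node is occupied and the last is empty. Move the last particle on the path to the final node. Then move the preceding particle to the node just vacated, and continue in this way. Each edge is used once, and the net effect is the exchange. At any time, at most four nodes differ from their initial state.

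Exchange $x$ with $x_*$, $y$ with $y_*$, and $z$ with $z_*$. Execute the gear, and then repeat the three exchanges. Execute every move one bit at a time, as in Section 2.1. This gives $\lesssim R_n$ changes of single bits, whose net effect is to reverse the data bits of $x,y,z$. Every rule involving a changed bit holds throughout. At any time, the set $J$ of bits that have been changed an odd number of times has at most $50$ elements, of which at most two are clock bits.

Implement each change of a bit $i$ by the flips of Lemma 2.4 for its column. Adding the same set $S_\omega(\text{column})$ twice has no effect, so the final spin configuration is exactly $T\sigma$. Every intermediate configuration has the form
$$\sigma'=\sigma+\sum_{j\in J}S_\omega(\text{column of }j)+S',\tag{3.5}$$
where $S'$ is a partial sequence of flips in a single box $X_i$.

We bound $E(\sigma')-E(\sigma)$ using (2.3), and write $L=L_n$.

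- The sweep in $X_i$ adds at most $L+2$ flux edges off the column.
- Consider the rules involving $J\cup\{i\}$. At all but $C_0\eta L$ heights, the bits of these rules have their decoded values in $\sigma$. At such heights the rules see the intended configuration just before or just after the change of $i$, and so they hold. Their total contribution is at most $C_0\eta L$.
- The clock terms and the error in (2.3) contribute at most $C_0\eta L$.

The product of the $U_Y$ changes by a factor of at most $e^{C_0L}\le e^{C_0\eta\beta L}$, and the tilt changes by a bounded factor. Therefore
$$\mu_\alpha(\sigma,\omega)\lesssim e^{1.01\theta n}\mu_\alpha(\sigma',\omega).$$

For fixed $\omega$, there are $\lesssim R_n^{51}$ translations of the form (3.5), and each sequence has $\lesssim R_n$ flips. Apply Cauchy–Schwarz, and change variables separately for each translation. For fixed paths we obtain
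$$\mu_\alpha\big(G(g\circ T-g)^2\big)\lesssim R_n^{53}e^{1.01\theta n}\mathcal E(W),$$
where $W$ is the union of the boxes along $P_x,P_y,P_z$ and $P_n^*$. Averaging with (3.2), and using $\mathcal E\le1$ and (1.2), gives
$$\Delta_n\lesssim R_n^{55}e^{1.01\theta n}/M_n\lesssim4^{-n}e^{-2\theta n/5}.\qquad∎$$

**Proposition 3.6.** *Define*
$$Z_n=\chi_n^*\big(\bar a_n\bar b_{n+1}^{\,2}-\bar b_n\bar a_{n+1}^{\,2}\big)\quad(n<N),\qquad Z_N=\bar a_N-e^{\alpha2^{-N}}\bar b_N .$$
*Then $\mathbb E\,Z_n^2\lesssim4^{-n}e^{-2\theta n/5}$ for all large $n\le N$.*

*Proof.* For $x\in I_N$, the map $T_x$ changes only reservoir spins, so $g\circ T_x=g$. By (3.3), $\mathbb E\,Z_N^2$ is the average over $x$ of $\mathbb E\big[a_x(Z_N-Z_N\circ T_x)\big]$. This is at most $C'/M_N$.

Now let $n<N$ and $Z=Z_n$. Expand one factor of $Z^2$ as an average over $x,y,z$. The terms with $y=z$ contribute at most $C'/M_n$. By (3.4), each of the other terms equals
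$$\mu_\alpha\Big(G\big[Zg^2-(Z\circ T)(g\circ T)^2\big]\Big).$$
We have $|Z\circ T-Z|\le C'/M_n$. Also by (3.4),
$$\mu_\alpha\big(G(g\circ T)^2\big)\le1,\qquad\mu_\alpha\big(G(Z\circ T)^2(g\circ T)^2\big)\le\mathbb E\,Z^2 .$$
We may therefore replace $Z\circ T$ by $Z$, at a cost of $C'/M_n$. Factor $g^2-(g\circ T)^2$ and apply Cauchy–Schwarz to get
$$\mathbb E\,Z^2\le\frac{C'}{M_n}+C'\Delta_n^{1/2}\big(\mathbb E\,Z^2+M_n^{-2}\big)^{1/2}.$$
Thus $\mathbb E\,Z^2\lesssim\Delta_n+1/M_n$, and Lemma 3.5 completes the proof. ∎

### 3.3. Entropy Production in Infinite Volume

**Theorem 3.7.** *There is $d_0$ such that, for every $d\ge d_0$, there are $r_0$ and a potential $\Phi^0\in\mathcal B_{r_0}$ on $\mathbb Z^d$ with the following property. For every $r\ge r_0$ there is $\delta>0$ such that, whenever $\Phi\in\mathcal B_r$, $\|\Phi-\Phi^0\|\le\delta$, and the rates satisfy Assumption 1.1 for $\Phi$, there are $\alpha_0>0$ and stationary measures $(\nu_\alpha)_{|\alpha|\le\alpha_0}$ for which:*

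*(a) the measures $\nu_\alpha$ are mutually singular;*

*(b) for $\alpha\ne0$, the measure $\nu_\alpha$ is singular with respect to every Gibbs measure of $\Phi$, and*
$$0<EP(\nu_\alpha)<\infty .$$

*Proof.* Take $\Phi^0$ and $\delta$ from Section 2, and $\alpha_0$ from Proposition 3.3. Define
$$\varphi(\rho)=\frac{\rho^2}{\rho^2+(1-\rho)^2},\qquad\rho_n^\alpha=\frac1{1+e^{-\alpha2^{-n}}}.$$
Then $0\le\varphi'\le2$ on $[0,1]$, and $\varphi(\rho_{n+1}^\alpha)=\rho_n^\alpha$.

Fix a large $n<N$. By Lemma 3.4, Proposition 3.6 and Chebyshev's inequality, the following hold outside an event of probability $\lesssim e^{-\zeta\theta n}$:
$$\bar a_k+\bar b_k\ge c'e^{-\theta k/100}\ \text{ and }\ |Z_k|\le2^{-k}e^{-\theta k/10}\quad(n\le k\le N),\qquad\chi_k^*=1\quad(n\le k<N).$$
When they hold, we have for $k<N$
$$\rho_k-\varphi(\rho_{k+1})=\frac{Z_k}{(\bar a_k+\bar b_k)(\bar a_{k+1}+\bar b_{k+1})^2\big(\rho_{k+1}^2+(1-\rho_{k+1})^2\big)},$$
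and at the last level
$$\rho_N-\rho_N^\alpha=\frac{Z_N}{(1+e^{\alpha2^{-N}})(\bar a_N+\bar b_N)} .$$
It follows that
$$2^k|\rho_k-\rho_k^\alpha|\le2^{k+1}|\rho_{k+1}-\rho_{k+1}^\alpha|+C'e^{-0.07\theta k},\qquad2^N|\rho_N-\rho_N^\alpha|\le C'e^{-0.07\theta N}.$$
Summing from $n$ to $N$, we obtain for all large $n$, uniformly in $N>n$ and $\xi$,
$$\mathbb P\big(2^n|\rho_n-\rho_n^\alpha|>e^{-\theta n/20}\big)\lesssim e^{-\zeta\theta n}.\tag{3.6}$$

Fix $\xi$, and let $\nu_\alpha$ be a weak subsequential limit of the measures $\nu$ as $N\to\infty$. Every site eventually belongs to the bulk. Thus (3.1) gives $\nu_\alpha(\mathcal L\psi)=0$ for all local $\psi$, and $\nu_\alpha$ is stationary.

The conditional probability, given $\sigma$, of the event in (3.6) is a local function that does not depend on $N$. Hence (3.6) holds for $\nu_\alpha$. By the Borel–Cantelli lemma,
$$2^{n+2}\big(\rho_n-\tfrac12\big)\longrightarrow\alpha\qquad\text{almost surely under }\nu_\alpha.\tag{3.7}$$
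For $\alpha=0$ we have $\nu=\mu_\Lambda^\xi$. Averaging (3.6) over $\xi$ shows that under every Gibbs measure the limit in (3.7) is $0$.

Let $\Omega_\alpha$ be the set of $\sigma$ for which the limit in (3.7) equals $\alpha$ with conditional probability one. The kernel that generates the auxiliary variables does not depend on $\alpha$, so these sets are disjoint. We have $\nu_\alpha(\Omega_\alpha)=1$, and every Gibbs measure is concentrated on $\Omega_0$. This proves both singularity statements.

In particular, $\nu_\alpha$ is not Gibbs for $\alpha\ne0$, so $EP(\nu_\alpha)>0$. Proposition 3.3, lower semicontinuity and Fatou's lemma give $EP(\nu_\alpha)\le1$. ∎

**Remark 3.8.** By [8], no potential has this property in dimension one or two. The value of $d_0$ obtained here is very large, and we have not tried to reduce it.

#### 3.3.1. Example: Random fields and couplings

Add to the Hamiltonian of $\Phi^0$ the terms
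$$\sum_p\varepsilon_p\sigma_p+\sum_{|p-q|=1}\varepsilon_{pq}\sigma_p\sigma_q ,$$
where the coefficients are independent and uniform on $[-\delta,\delta]$. This destroys the gauge symmetry and couples the unused sites to the rest of the system. Theorem 3.7 nevertheless applies to every realization. In particular, the heat-bath dynamics of the perturbed model is not ergodic and has irreversible stationary states.

## 4. Summary and Future Work

We have shown that in high dimensions detailed balance does not force stationary states to be reversible, even for bounded finite-range potentials and uniformly positive rates. The potentials for which it fails contain an open set. The Holley–Stroock theorem therefore cannot be extended to all dimensions by restricting to a dense class of potentials. The new states have finite total entropy production, and they are indexed by a chemical potential at infinity.

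Two questions remain. The first is whether an open set of such potentials exists already for $d=3$. Our estimates lose a fixed power of $R_n$ and use a ratio of only two between the barriers for leakage and transport. Both would need to be improved. The second is the translation invariant case, including the nearest-neighbor ferromagnet. Our network is written into the potential, and the argument does not show that a homogeneous system could maintain such a structure while a current flows through it.

## Appendix A. Tools for Proving Theorem 3.7

We work in one box $X_i$ and write $L=L_i$.

**Lemma A.1.** *Every $\Gamma\in\mathcal G_i$ has a sweep with the properties stated in Section 2.3.*

*Proof.* Consider the edges of $\Gamma$ that are orthogonal to the first axis and lie in $\{x_1\le t\}$. Let $\Gamma_t$ be their projection, modulo two, onto the cross-section of the box. Let $S$ be the union of the slabs $[t,t+1]\times\Gamma_t$ over $t<L$.

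In the plane $\{x_1=t\}$, the set $\partial S$ equals $\Gamma_{t-1}+\Gamma_t$, which is the part of $\Gamma$ in that plane. An inner edge $[t,t+1]\times\{v\}$ belongs to $\partial S$ exactly when $v$ has odd degree in $\Gamma_t$. Sum the even-degree conditions for $\Gamma$ at the inner vertices $(t',v)$ with $t'\le t$. Since $\Gamma$ avoids the left side of the box, $v$ has odd degree in $\Gamma_t$ exactly when that edge belongs to $\Gamma$. Hence $\partial S=\Gamma$.

Add the faces of $S$ slab by slab, from left to right. After each complete slab, the boundary is contained in the union of $\Gamma$ and one projection. Each slab has at most $|\Gamma|$ faces. All intermediate boundaries therefore have at most $6|\Gamma|$ edges, and $|S|\le CL^2$.

For the column, $S$ is the rectangle $[0,L]\times\{0\}\times[0,30L]$. In this case we add its faces row by row from the bottom, proceeding in each row outward from the column. An intermediate boundary consists of an initial segment of the column, at most $L$ horizontal edges, and at most one further vertical edge. ∎

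*Proof of Lemma 2.4.* Let $P$ be the set of inner faces whose spin belongs to some open set. Call two faces adjacent if they lie on a common unit cube, and call the components of $P$ *clusters*.

For a cluster $K$, let $K^+$ be the set of cubes having a face in $K$. Let $\hat K\subset X_i$ be the smallest rectangular box containing these cubes. A set of edges $\Gamma$ *hits* $K$ if $\hat K$ contains an edge of $\Gamma$. Let $\mathcal N(\Gamma)$ be the total number of faces in the clusters hit by $\Gamma$.

We call $X_i$ *good* if $\mathcal N(\partial S^l)\le\tau L$ for every step $S^l$ of every sweep. The small constant $\tau=\tau(d,r)>0$ is chosen below.

*The modified sweep.* Suppose that $\partial S$ does not hit $K$. Then every edge interior to $\hat K$ lies on an even number of faces of $S$. It follows that, on the faces interior to $\hat K$, the set $S$ is the boundary of a set of cubes. Indeed, one may label each cube by the parity of the number of faces of $S$ crossed on a path from a fixed cube, and this parity is independent of the path.

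Discarding the cubes outside $K^+$ does not alter the boundary on $K$. We can therefore choose $\phi_K\subset K^+$, as a function of $S\cap K$ alone, whose boundary agrees with $S$ on $K$. Define
$$S_\omega=S+\sum_{K\text{ not hit by }\partial S}(\text{inner faces of the boundary of }\phi_K).$$
Then $\partial S_\omega=\partial S$, and so $E(\sigma+S_\omega)=E(\sigma+S)$. A face of $P$ on a cube of $K^+$ belongs to $K$. Hence $S_\omega\cap P$ is contained in the clusters hit by $\partial S$.

Consider consecutive steps $S^l$ and $S^{l+1}$, which differ in one face. If that face belongs to a cluster, then the cluster is hit by $\partial S^l$ or by $\partial S^{l+1}$. A cluster hit by neither therefore has the same $\phi_K$ at both steps.

On the good event, $S^l_\omega$ and $S^{l+1}_\omega$ thus differ in at most $1+24\tau L$ faces. Flip these faces one at a time, and put $S_\omega(\Gamma)=S^k_\omega$. The total number of flips is at most $CL^3$.

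Each flip changes $E$ by at most $C_0$. This gives the first bound in (2.3) when $\tau$ is small, since $L\ge L_{n_0}$ is large. Every intermediate set meets $P$ only in clusters hit by $\partial S^l$ or $\partial S^{l+1}$, and so in at most $2\tau L$ faces. Each spin belongs to at most $C_{d,r}$ sets $Y$, and each factor $U_Y$ changes by a ratio of at most $4$. The second bound in (2.3) follows once $4^{2\tau C_{d,r}}\le e$.

*The probability of the good event.* Condition on $\sigma$. Any $k$ spins contain at least $k/(2r+1)^d$ spins at mutual distance greater than $r$. These belong to $P$ independently, each with probability at most $3\delta C_{d,r}$. Hence any $k$ given faces all lie in $P$ with probability at most $q^k$, where $q\to0$ as $\delta\to0$.

At most $C_0^k$ connected sets $K$ of $k$ faces have a given edge in $\hat K$. Summing over collections of disjoint connected sets hit by $\Gamma$, we obtain for any $t>0$
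$$\mathbb E\big[e^{t\mathcal N(\Gamma)}\,\big|\,\sigma\big]\le\exp\Big(|\Gamma|\sum_{k\ge1}(C_0qe^t)^k\Big)\le e^{|\Gamma|},$$
provided that $\delta$ is small enough in terms of $t$.

There are at most $e^{CL}$ sets $\partial S^l$, each with at most $CL$ edges. By Markov's inequality, the box fails to be good with conditional probability at most $e^{2CL-t\tau L}$. Choose $t=(2C+2\beta)/\tau$, and then choose $\delta$. The resulting bound is $e^{-2\beta L}$, as required. ∎
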